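# Quasi-polynomial correlation length in percolation, and strict monotonicity under columnar disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical point of bond percolation on $\mathbb Z^d$, $d\ge3$, with randomly deleted columns is strictly decreasing in the density of remaining columns. This answers a question of Hilário, Sá and Sanchis. The proof requires a new near-critical estimate for ordinary percolation: the correlation length at $p_c-\delta$ is at most $\exp(C\log^2(1/\delta))$. The previous bound was $\exp(C\delta^{-2})$.

## 1. Results

Throughout, $d\ge3$ and $p_c$ is the critical point of bond percolation on $\mathbb Z^d$. Let $\Lambda\subset\mathbb Z^{d-1}$ contain each site independently with probability $\rho$, and perform bond percolation with parameter $p$ on $\Lambda\times\mathbb Z$. Let $p_c(\rho)$ be the critical point of this model, introduced in [GHS]. Let $\rho_c$ be the critical point of site percolation on $\mathbb Z^{d-1}$. Then $p_c(1)=p_c$, and $p_c(\rho)\le1/2$ for $\rho>\rho_c$.

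For $d=3$, Hilário, Sá and Sanchis [HSS] proved that $\sup_{\rho>\rho_c}p_c(\rho)<1/2$, and asked whether the curve is strictly monotone. This is known for independent deletion of sites [CS], by the method of Aizenman and Grimmett [AG]. For columns, the available enhancement theorems concern the plane and slabs [DHKS, CSS, BSSS]. Both [DHKS] and [HSS] identify the lack of near-critical estimates as the obstacle in higher dimensions. To our knowledge, even $p_c(\rho)>p_c$ for all $\rho<1$ was open for $d=3$.

**Theorem A.** For every $d\ge3$, the function $\rho\mapsto p_c(\rho)$ is strictly decreasing on $(\rho_c,1]$.

Let $B_n=[-n,n]^d$, $\theta_n(p)=\mathbb P_p(0\leftrightarrow\partial B_n)$ and $1/\xi(p)=\lim_n-\frac1n\log\theta_n(p)$.

**Theorem B.** For every $d\ge3$ there is $A<\infty$ such that, for $0<\delta<p_c$ and $N=\exp(A\log^2(1/\delta))$,
$$\xi(p_c-\delta)\le N\qquad\text{and}\qquad p_c\big(\mathbb Z^2\times[-N,N]^{d-2}\big)\le p_c+\delta .$$

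The best previous bound we know in general dimension, and in particular for $d=3$, is $N=\exp(C\delta^{-2})$, due to Duminil-Copin, Kozma and Tassion [DKT]. The expected polynomial bound, known for $\xi$ in high dimensions, remains open. So does the continuity of $p_c(\rho)$.

Sections 3–4 prove Theorem B. Section 5 deduces that $p_c(\rho)>p_c$. Sections 6–8 show, independently, that the curve has no flat piece above $p_c$.

## 2. Conventions and quoted results

Distances and diameters use the sup norm. We write $B_r(x)=x+B_r$, and $D_r(x)$ for the corresponding box in the base $\mathbb Z^{d-1}$. Constants $c,C$ change from line to line. We use the Harris and BK inequalities, Russo's formula, and $\theta_n(p)\le Cn^{d-1}e^{-n/\xi(p)}$; see [G]. We also use the following results.

**(KN) Gluing inequality.** On a finite graph with independent edges of arbitrary probabilities, for every vertex $o$ and vertex sets $A,T$,
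$$\mathbb P(o\leftrightarrow T)\ge\mathbb P(o\leftrightarrow A)\min_{a\in A}\mathbb P(a\leftrightarrow T).$$
This is Conjecture 1 of Kozma and Nitzan [KN], with $T$ contracted to a vertex. It was proved in 2026; see [BR] for a proof, and also [Go]. By [KN], it implies that there is no infinite cluster at $p_c$.

**(MF)** If $p\ge p_c$ or $\xi(p)\ge n$, then $\theta_n'(p)\ge\frac4e(1-\theta_n(p))$ [DKT, §3]. Hence $\theta_n(p+\delta)\ge\delta$ for $\delta\le1/4$.

**(T) Universal tightness** [H, §2]. On a finite graph, let $M$ be the least integer such that a cluster of size at least $M$ exists with probability at most $1/e$. The cluster $\mathcal C$ of any vertex satisfies $\mathbb P(|\mathcal C|\ge tM)\le Ce^{-ct}\,\mathbb P(|\mathcal C|\ge M)$ for $t\ge1$.

**(Pl) Plünnecke's inequality** [TV, §6.5]. If $|S+\Gamma|\le K|S|$, the $j$-fold sumset of $\Gamma$ has at most $K^j|S|$ elements.

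**(Sh) Shearer's inequality.** Let $\nu$ be a product measure, and let $T$ be a random set containing each coordinate with probability at most $h$. Then the marginals of any measure $\mu$ satisfy $\mathbb E\,\mathrm{KL}(\mu_T\|\nu_T)\le h\,\mathrm{KL}(\mu\|\nu)$. This follows from the chain rule and convexity of relative entropy.

**(LS) Poincaré and log-Sobolev inequalities.** Suppose all edge probabilities lie in a fixed compact subset of $(0,1)$. If an event has probability $t$ and its expected number of pivotal edges is $I$, then $t(1-t)\le I$ and $t\log(1/t)\le CI$.

**(P)** For $p>p_c$ and large $n$, with probability at least $1-e^{-cn}$, a cube of side $n$ has a cluster touching all its faces and no other cluster of diameter at least $n/2$ [GM, P].

## 3. From one arm to two points

**Proposition 1.** Let $\delta\le1/2$, $p+\delta\le1$, $N\le e^{1/\delta}$ and $\theta_N(p)\ge\delta$. Then, with $C=C(d)$,
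$$\mathbb P_{p+\delta}(0\leftrightarrow x\text{ in }B_{10m})\ge\delta^C\qquad(1\le m\le N/3,\ x\in B_m).$$

*Proof.* Let $\mathcal C_m$ be the cluster of $0$ inside $B_m$, and $\mathcal C_m'$ an independent copy.

*Step 1: sprinkling produces a difference set.* For $q\ge p$ and $\varepsilon>0$,
$$\mathbb P_{q+\varepsilon}(y\in\mathcal C_{3m})\ge\varepsilon\,\mathbb P_q(y\in\mathcal C_m-\mathcal C_m').\tag{1}$$
We may assume $y\in B_{2m}$. Condition on the $q$-cluster $S=\mathcal C_{3m}\supset\mathcal C_m$, and suppose $y\notin S$. The edges not touching $S$ are unconditioned. So $y$ is joined in $B_{3m}\setminus S$ to a neighbour of $S$ with probability at least $\mathbb P_q((y+\mathcal C'_m)\cap S\neq\emptyset)$. Raising $q$ by $\varepsilon$ opens the missing edge with probability at least $\varepsilon$.

*Step 2: difference sets are large.* Suppose $\mathcal C'_m$ reaches $\partial B_m$. Let $\Gamma=-\Gamma$ be the union of its images under the lattice symmetries fixing $0$. For each $i$ and $|t|\le m$, the set $\Gamma$ contains a point with $i$th coordinate $t$. It also contains the point obtained by negating the other coordinates. Thus $2te_i\in\Gamma+\Gamma$, and the $2d$-fold sumset of $\Gamma$ has at least $m^d$ elements.

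Put $a=1/(2d)$. By (Pl), $|S+\Gamma|\ge m^{da}|S|^{1-a}$ for every finite $S$. The law of $\mathcal C_m'$ is symmetric, so summing (1) over $y$ gives, for $m\le N$,
$$\mathbb E_{q+\varepsilon}|\mathcal C_{3m}|\ge c\varepsilon\delta\,m^{da}\,\mathbb E_q|\mathcal C_m|^{1-a}.$$

*Step 3: iteration.* Let $M$ be as in (T) for $q$-percolation on $B_m$. Then (T) gives $\mathbb E_q|\mathcal C_m|^{1-a}\ge cM^{-a}\,\mathbb E_q|\mathcal C_m|$. Counting connected pairs in $B_m$ gives $M^2\le Cm^d\,\mathbb E_q|\mathcal C_{2m}|$. So $u(m,q)=m^{-d}\,\mathbb E_q|\mathcal C_m|$ satisfies
$$u(3m,q+\varepsilon)^{1+a/2}\ge c\varepsilon\delta\,u(m,q).$$
Let $k$ be the least integer with $(1+a/2)^{-k}\le\delta$, and put $\varepsilon=\delta/(k+1)$. We always have $\log(1/u)\le d\log N\le d/\delta$. Iterating $k$ times from the scale $\lfloor m/3^k\rfloor$ therefore gives
$$u(m,p+k\varepsilon)\ge\delta^C\qquad(m\le N).$$
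For $m<3^k\le\delta^{-C}$ this bound is trivial.

*Step 4: a pointwise bound.* Let $H_t=\{x_1=t\}$. We use a standard reflection argument. If some point of $H_t$ lies in $\mathcal C_n$ with probability $s$, then by Harris $0\leftrightarrow2te_1$ in $B_n\cup B_n(2te_1)$ with probability at least $s^2$.

By Step 3, this applies at $p+k\varepsilon$ with $n=m$ and $s=\delta^C$, for at least $\delta^Cm$ values of $t$. Concatenating such connections in directions $e_2,\dots,e_d$ gives $\mathbb E|\mathcal C_{3m}\cap H_0|\ge\delta^Cm^{d-1}$.

For any $|t|\le m$, the cluster $\mathcal C_{3m}$ meets $H_t$ with probability at least $\delta/(2d)$. In that case $|(\mathcal C_{3m}-\mathcal C_{3m}')\cap H_t|\ge|\mathcal C'_{3m}\cap H_0|$. By (1), at parameter $p+\delta$ some point of $H_t$ lies in $\mathcal C_{9m}$ with probability at least $\delta^C$. Now reflect, concatenate in the $d$ directions, and correct parities with at most $d$ single edges. ∎

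## 4. Proof of Theorem B

It suffices to prove the following, for some $A$ and all small $\delta$, with $N=\lfloor\exp(A\log^2(1/\delta))\rfloor$:
$$\theta_N(p)\ge\delta\quad\Longrightarrow\quad\mathbb Z^2\times[-N,N]^{d-2}\text{ percolates at }q=p+\delta.\tag{2}$$
Indeed, (MF) then shows that the slab percolates at $p_c+2\delta$ and that $\xi(p_c-3\delta)<N$. Enlarging $A$ gives the theorem.

Fix a small $\varepsilon=\varepsilon(d)$, specified at the end of the section. Put $D=d2^d$ and $\eta=\varepsilon^D/2$. Let $\kappa=\delta^C\le\delta$ be the bound in Proposition 1, and let $K=\lceil\kappa^{-9}\rceil$.

Since $\theta_N(q)\ge\delta$, there is $m=K^j$ with $j\le\eta^{-1}\log(1/\delta)+1$ such that $\ell=Km$ satisfies
$$\theta_\ell(q)\ge(1-\eta)\theta_m(q).\tag{3}$$
We choose $A$ so that all these scales are at most $\sqrt N$. This is where the factor $\log^2(1/\delta)$ arises. Finally, put
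$$h=\kappa^3,\qquad r=m\lceil\kappa^{-6}\rceil,\qquad k=\lceil\kappa^{-2}\rceil,\qquad M=30rk\le120\kappa\ell .$$

The coordinate hyperplanes through $x$ divide the faces of $B_\ell(x)$ into $D$ *quarter-faces*. Call an edge *free* if its probability is at least $q$. The next lemma is a quantitative version of the target lemma of [KN]. The new idea is to condition only on a sparse random set of boxes, which keeps $\ell/m$ polynomial in $1/\kappa$.

**Lemma 2.** Consider independent percolation on a finite subgraph $G$ of $\mathbb Z^d$. Let $U$ be a box of diameter at most $20\ell$, let $U_0$ be its $M$-neighbourhood, and let $o\notin U_0$. Suppose that for each $x\in U_0$, all edges of $B_\ell(x)$ are free and $T$ contains a quarter-face of $B_\ell(x)$. Then, for small $\delta$,
$$\mathbb P(o\leftrightarrow T)\ge\mathbb P(o\leftrightarrow U)-3\varepsilon .$$

*Proof.* For $x\in U_0\cap3m\mathbb Z^d$, let $\omega_x$ be the configuration in $B_m(x)$. These boxes are disjoint. Mark each such $x$ independently with probability $h$. Let $\mathcal G$ consist of the marks and the configurations $\omega_x$ at marked points. We use two facts.

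(a) For any event $F$, given $\omega_x$ and given that $x$ is marked, $\mathbb P(F\mid\mathcal G)$ has mean $\mathbb P(F\mid\omega_x)$ and variance at most $h$. Indeed, in the orthogonal (Hoeffding) decomposition, a component depending on $j\ge1$ other boxes survives with probability $h^j$.

(b) If a function $Y$ of the configuration takes at most $n$ values, then the law of $(Y,\mathcal G)$ is within total variation $\sqrt{h\log n}$ of the product of its marginals. Indeed, (Sh) applied to the laws given $Y$ bounds the mutual information by $h\log n$, and Pinsker's inequality applies.

*Seeds.* Call $x$ a *seed* if $\mathbb P(x\leftrightarrow T\mid\omega_x)\ge1-\varepsilon$. This increasing event has probability at least $\kappa/(2D)$. To see this we may assume that all edges of $B_\ell(x)$ have probability $q$. By (3) and Markov's inequality, with probability at least $\theta_m/2$,
$$\mathbb P(x\leftrightarrow\partial B_\ell(x)\mid\omega_x)\ge1-2\eta .$$
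By Harris, some quarter-face is then reached inside $B_\ell(x)$ with conditional probability at least $1-\varepsilon$. Symmetry gives the claim.

*Good vertices.* Let $\mathcal A$ be the set of marked $x$ with $\mathbb P(x\leftrightarrow T\mid\mathcal G)\ge1-2\varepsilon$. Call a vertex $y$ with $B_{10r}(y)\subset U_0$ *good* if
$$\mathbb P(y\leftrightarrow\mathcal A\text{ in }B_{10r}(y)\mid\mathcal G)\ge\kappa/4 .$$
We claim that each such $y$ is good with probability at least $1-C\kappa$.

Call $x\in B_r(y)$ *promising* if it is a marked seed and $\mathbb P(y\leftrightarrow x\text{ in }B_{10r}(y)\mid\omega_x)\ge\kappa/2$. These events are independent. By Proposition 1 and Harris, each has probability at least $ch\kappa^2$. So the number of promising points has mean $\lambda\ge1/\kappa$, and is at least $\lambda/2$ except with probability $4\kappa$.

By (a), a promising point fails to witness that $y$ is good with conditional probability at most $h/\varepsilon^2+16h/\kappa^2\le17\kappa$. Markov's inequality for the number of such failures proves the claim.

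*Reaching $\mathcal A$.* For $1\le i\le k$, let $U_i$ be the $30r(k-i)$-neighbourhood of $U$. Let $S_i$ be the set of vertices at distance $15r$ from $U_i$, and let $G_i$ be $G$ without the edges inside $U_i$. Let $\mathcal F_i$ be generated by $\mathcal G$ and the configuration on $G_i$. Define
$$H_i=\{o\text{ is joined in }G_i\text{ to a good vertex of }S_i\},\qquad W_i=\{o\leftrightarrow\mathcal A\text{ in }G_i\}.$$
Define $G_0,\mathcal F_0,W_0$ in the same way.

On $\{o\leftrightarrow U\}$, choose an open path from $o$ to $U$ by a fixed rule, and apply (b) to its first vertex in $S_i$. Since $\log N\le1/\kappa$, this gives
$$\mathbb P(H_i)\ge\mathbb P(o\leftrightarrow U)-C\kappa .$$

For $y\in S_i$ we have $B_{10r}(y)\subset U_{i-1}\setminus U_i$. Hence (KN), applied in $G_i$ given $\mathcal F_{i-1}$, yields $\mathbb P(W_i\mid\mathcal F_{i-1})\ge\frac\kappa4\mathbb P(H_i\mid\mathcal F_{i-1})$. Therefore
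$$1\ge\sum_{i=1}^k\mathbb P(W_i\setminus W_{i-1})\ge\frac\kappa4\sum_{i=1}^k\mathbb P(H_i\setminus W_k).$$
Some term of the last sum is at most $4\kappa$, so $\mathbb P(o\leftrightarrow\mathcal A)\ge\mathbb P(o\leftrightarrow U)-C\kappa$. Finally, (KN) applied given $\mathcal G$ shows that $\mathbb P(o\leftrightarrow T)\ge(1-2\varepsilon)\mathbb P(o\leftrightarrow\mathcal A)$. ∎

**Corollary 3.** Let $a\in\{3,5\}$. If $B_{(a+2)\ell}(z)$ is free and does not contain $o$, then
$$\mathbb P(o\leftrightarrow B_{2\ell}(z))\ge\mathbb P(o\leftrightarrow B_{a\ell}(z))-12d\varepsilon .$$

*Proof.* Let $U$ be centred at $z$ with half-widths $a_j\ge\ell$. In Lemma 2, use quarter-faces normal to $e_i$ that point towards $z$ in every coordinate. They lie in the box with half-widths $\max(a_i+M-\ell,\ell)$ in direction $i$ and $a_j+M$ in the other directions. Apply this $a-1$ times for each $i$. ∎

Taking $a=3$, a target $B_{2\ell}(z)$ can be moved by distance $\ell$ at cost $12d\varepsilon$, inside a free tube of radius $5\ell$.

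*Proof of (2).* We follow the exploration scheme of [KN]. Fix $\gamma>0$ such that $1-9\gamma$ exceeds the site threshold of $\mathbb Z^2$. Fix $J$ with $(1-\gamma/2)^J\le\gamma$. Choose $\varepsilon$ so that $12d\varepsilon(10J+40)\le\gamma/2$.

For $v\in\mathbb Z^2$, put $z_v=((10J+40)\ell v,0)$, and call $Q_v=B_{10\ell}(z_v)$ its hub. For neighbours $v,w$, the corridor $L_{vw}$ consists of the non-hub edges of the tube of radius $7\ell$ from $z_v$ to $z_w$. Its $j$th *stub* is the part of radius $5\ell$ reaching distance $10j\ell$ from $Q_v$.

Let $\mathcal R$ be the set of edges revealed so far. Call $(v,w)$ *ready* if
$$\mathbb P\big(0\leftrightarrow B_{2\ell}(z_w)\text{ in }\mathcal R\cup L_{vw}\cup Q_w\ \big|\ \omega_{\mathcal R}\big)\ge1-\gamma .$$
Revealing edges outside $L_{vw}\cup Q_w$ preserves readiness.

By finite energy, we may give probability one to the edges of $Q_0$, its four corridors and the four neighbouring hubs. Reveal $Q_0$ and declare $0$ examined and good. Then repeat the following step:

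1. Choose an unexamined $w$ with a good neighbour $v$, and reveal $L_{vw}\cup Q_w$.
2. For each unexamined neighbour $u$ of $w$, reveal the stubs $1,\dots,J$ of $L_{wu}$ in order, stopping as soon as $(w,u)$ is ready.
3. Declare $w$ good if all these pairs become ready.

Fix $u$. Let $F_j$ be the event that $0$ is joined to the far end of stub $j$, using that stub, $L_{vw}\cup Q_w$ and the edges revealed before this step. Since $(v,w)$ is ready, Corollary 3 inside $Q_w$ and stub $J+1$ shows that $F_J$ has conditional probability at least $1-2\gamma$.

Suppose that, after stub $j<J$ is revealed, $F_{j+1}$ has conditional probability at least $1-\gamma/2$. Apply Corollary 3 with $a=5$ at the end of stub $j+1$, and then move the target to $z_u$. This shows that $(w,u)$ is ready. So the probability that $F_J$ occurs and $(w,u)$ never becomes ready is at most $(1-\gamma/2)^J\le\gamma$.

Thus each examined site is good with conditional probability at least $1-9\gamma$. By comparison with site percolation [GM, Lemma 1], the exploration continues forever with positive probability. Readiness of $(w,u)$ implies $0\leftrightarrow Q_w$, so the cluster of $0$ is then infinite. Since $10\ell\le N$, this proves (2) and Theorem B. ∎

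## 5. Any dilution raises the critical point

We now compare models on a torus. Each edge is either absent, and then regarded as closed, or has probability in a fixed compact subset of $(0,1)$. Fix vertices $o,z$ and put $f=\mathbb P(o\leftrightarrow z)$. Let $I_e$ be the probability that $e$ is pivotal, and $I(F)$ its sum over the present edges of $F$. Note that $I_e\le Cf$.

The *weight* of a connected subgraph is the probability that it is exactly an open cluster. The following superposition argument is adapted from [DHKS].

**Lemma 4.** Let a vertex set $Q$ contain the edges $e,e'$ but neither $o$ nor $z$. Suppose that for all distinct $a,b\in Q$ with neighbours outside $Q$, the connected subgraphs of $Q$ in which $e'$ is a bridge separating $a$ from $b$ have total weight at least $W$. Then $I_e\le C|Q|^2I_{e'}/W$.

*Proof.* For edges $g,g'$ leaving $Q$ at distinct vertices $a,b$, let $F$ be the event that $o\not\leftrightarrow z$ and that $o,z$ are joined off $Q$ to the outer ends of $g,g'$ respectively. If $e$ is closed and pivotal, some such $F$ occurs. So we can choose $g,g'$ with $\mathbb P(F)\ge cI_e/|Q|^2$.

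For a subgraph $H$ as in the statement, require the following:

- $H$, $g$ and $g'$ are open, and all other edges touching $H$ are closed;
- the two outer connections occur, and $o\not\leftrightarrow z$ off $H$.

These requirements are independent, and the second has probability at least $\mathbb P(F)$. Together they make $e'$ pivotal. The resulting events are disjoint for different $H$, so summing over $H$ proves the lemma. ∎

Taking $Q$ to be a plaquette and $H$ an arc, we get
$$I_e\le CI_{e'}\quad\text{if }e,e'\text{ lie on a plaquette of present edges avoiding }o,z.\tag{4}$$
Iterating (4) moves a pivotal edge at a cost exponential in the distance. Near $p_c$ the exponential rate can be made arbitrarily small.

**Lemma 5.** For every $\varepsilon>0$ there are $t$ and $\delta_0>0$ with the following property. Suppose $B_{10t}(x)$ avoids $o,z$, and all edges touching it have probability within $\delta_0$ of $p_c$. If $e$ is incident to $x$ and $|y-x|\le2t$, then $I_e\le e^{\varepsilon t}I_{e'}$ for some edge $e'$ in $B_t(y)$.

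*Proof.* Weights are continuous in the edge probabilities, so we estimate them at $p_c$. There, clusters are finite but have infinite mean size. Hence, for infinitely many $s$, the cluster of $0$ has diameter exactly $s$ with probability at least $s^{-d-2}$.

By symmetry and translation, there is $v$ with $v_1=s$ such that the connected subgraphs of $[0,s]\times[-s,s]^{d-1}$ containing $0$ and $v$ have total weight at least $s^{-C}$. Joining two disjoint subgraphs by an edge gives weight at least $p_c$ times the product of their weights.

Tile space by cubes of side $L=2s+2$. On each face of $[0,L)^d$, call the point whose other coordinates equal $s$ a *port*, and likewise for the other tiles. Joining the above family to its mirror image, the subgraphs of a tile connecting two opposite ports have total weight at least $L^{-C}$.

Let $t=kL$. Let $Q$ be the cube of $(16k+1)^d$ tiles centred at the tile of $x$. Let $e'$ join a port of the tile of $y$ to the adjacent port of a neighbouring tile.

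Given distinct $a,b\in\partial Q$, there is a self-avoiding path of tiles from the tile of $a$ to that of $b$, passing through $e'$, with at most $C$ turns. If the two tiles coincide, take a cycle. To construct it, follow the axis line through $e'$ across $Q$, and complete it in the boundary layer.

In straight tiles use the subgraphs above. In turning and end tiles use simple paths; if $a,b$ share a tile, use two disjoint paths, which exist by 2-connectivity. The total weight is at least $e^{-CL^d}L^{-Ck}$. Apply Lemma 4, taking first $L$ and then $k$ large. ∎

The next criterion is a multiscale argument in the style of Campanino and Klein [CK]. Write $\mathbb P^\Lambda_p$ for the law given $\Lambda$.

**Lemma 6.** Let $p\le2/3$ and $b=20d^2$. Suppose that for some $n\ge n_0(d)$, the bound $\mathbb P^\Lambda_p(0\leftrightarrow\partial B_n)\le e^{-\sqrt n}$ holds with probability at least $1-n^{-b}$. Then there is no percolation at $(\rho,p)$.

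*Proof.* Put $T(L)=\lceil\exp(L^{1/4})\rceil$. Call $x\in\mathbb Z^{d-1}$ *$L$-good* if, given $\Lambda$, the vertex $(x,0)$ reaches the boundary of $D_L(x)\times[-T(L),T(L)]$ with probability at most $e^{-\sqrt L}$. This depends only on $\Lambda\cap D_L(x)$. We show that the bound $\mathbb P(x\text{ is }L\text{-bad})\le L^{-b}$ passes from $L$ to $L'=L^{8d}$. Starting from $L=n$, this proves the lemma.

Let $J=16d$. The probability that $D_{L'}(x)$ contains $J$ bad sites at mutual distances greater than $2L$ is at most $((3L')^dL^{-b})^J\le(L')^{-b}$. Otherwise its bad sites are covered by fewer than $J$ boxes of radius $2L$. We show that $x$ is then $L'$-good.

Cut an open path into *steps*, each ending on the boundary of the $L$-cylinder centred at its start. By BK, a given vertex starts $j$ steps, all beginning over good sites, with probability at most $(CL^dT(L)e^{-\sqrt L})^j\le e^{-j}$.

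A path reaching the side of the $L'$-cylinder contains $L'/(3JL)$ consecutive such steps. This has probability at most $C(L')^dT(L')e^{-L'/(3JL)}$.

For the top and bottom, call a height *blocking* if two conditions hold:

- the upward edges at that height within distance $L^2$ of the bad sites are closed;
- no other vertex at that height starts $L$ steps inside the $L'$-cylinder.

By Harris, a height is blocking with probability at least $\frac12\exp(-CL^{2d-2})$. Heights $3LT(L)$ apart are independent. Since $T(L')\ge\exp(L^{2d})$, the top or bottom is reached with probability at most $\exp(-T(L')^{1/2})$. The two bounds sum to less than $e^{-\sqrt{L'}}$. ∎

**Proposition 7.** For every $\rho<1$ we have $p_c(\rho)>p_c$.

*Proof.* Work on the torus of side $4n$, with $o=0$ and $|z|=n$. Put $w=\lceil C_1\sqrt{\log n}\rceil$. For a suitable $C_1=C_1(\rho,d)$, with probability at least $1-n^{-b}$, every base box of radius $w$ contains a site outside $\Lambda$. Fix such a $\Lambda$.

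Choose $\varepsilon$ with $4A\varepsilon^2C_1^2<1/4$, and put $\delta=e^{-2\varepsilon w}$. By Theorem B, $\xi(p_c-\delta)\le n^{1/4}$ for large $n$.

Call the edges over $\Lambda$ *old*, and all other lattice edges *new*. Interpolate linearly, lowering the old probabilities from $p_c+\delta$ to $p_c-\delta$ while raising the new ones from $p_c/4$ to $p_c/2$.

Take an old edge at distance at least $Cw$ from $o$ and $z$. At most $w/t$ applications of Lemma 5, followed by boundedly many applications of (4), move it to a new edge within distance $Cw$. Hence
$$I(\text{old})\le Cw^de^{\varepsilon w}I(\text{new})+Cw^df .$$
For large $n$, Russo's formula gives $f'\ge-C\delta w^df$ along the interpolation. Therefore
$$\mathbb P^\Lambda_{p_c+\delta}(0\leftrightarrow z)\le2\theta_n(p_c-\delta)\le Cn^{d-1}e^{-n^{3/4}}.$$
Sum over $z$ and apply Lemma 6. ∎

## 6. Coupling two densities

It remains to prove the following.

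**Proposition 8.** Let $0<\rho<\rho'<1$ and $p_c<p<1$. There is $\delta>0$ such that percolation at $(\rho,p+\delta)$ implies percolation at $(\rho',p-\delta)$.

Adding columns independently leaves arbitrarily large regions unimproved, so we add them in a dependent way. We work on a torus of side $n$, where $n$ is a multiple of all the fixed lengths below.

**Lemma 9.** Let $0<\sigma<\sigma'<1$, let $k$ be large, and let $D$ be a base box of side $3k$. Write $\zeta\prec\zeta'$ if $\zeta\subset\zeta'\subset D$ and either $\zeta=D$, or every component of $\zeta$ with at least $k$ sites is adjacent to $\zeta'\setminus\zeta$. Then Bernoulli subsets of $D$ with densities $\sigma,\sigma'$ can be coupled so that $\zeta\prec\zeta'$ almost surely.

*Proof.* For a nonempty family $\mathcal A$ of subsets of $D$, let $\mathcal A^+=\{\zeta':\zeta\prec\zeta'\text{ for some }\zeta\in\mathcal A\}$. This family is increasing and contains $D$. By Strassen's theorem, it suffices to show that $\mathbb P_\sigma(\mathcal A)\le\mathbb P_{\sigma'}(\mathcal A^+)$.

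Let $\tau=(\sigma+\sigma')/2$, $x=\mathbb P_\sigma(\mathcal A)$ and $y=\mathbb P_\tau(\mathcal A^+)$; we may assume $y<1$. Take the usual monotone coupling $(\zeta,\zeta')$ of densities $\sigma,\tau$. All errors below are uniform in $\mathcal A$ as $k\to\infty$.

Given $\zeta'$, failure of $\zeta\prec\zeta'$ requires an entire component of $\zeta'$ with at least $k$ sites to lie in $\zeta$. This has probability $o(1)$, so $1-x\ge(1-o(1))(1-y)$.

If $\zeta$ omits at least $k$ sites, isoperimetry gives each of its large components at least $c\sqrt k$ neighbours in $D$. Given such a $\zeta$, we have $\zeta\prec\zeta'$ with probability $1-o(1)$. The probability of omitting fewer than $k$ sites is $o(\tau^{|D|})=o(y)$. Hence $x\le(1+o(1))y$.

Thus $\log\frac x{1-x}\le\log\frac y{1-y}+o(1)$. By Russo's formula and the Poincaré inequality, the log-odds of $\mathcal A^+$ increase by at least $\sigma'-\tau$ between $\tau$ and $\sigma'$. This proves the required inequality. ∎

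Lemma 9 does nothing for fully occupied regions. Around those we add a sparse grid. For a perfect square $M$, the *grid* $\mathsf G_M$ is the set of base sites with some coordinate congruent modulo $M$ to one of $-\sqrt M,\dots,\sqrt M-1$.

Fix $\rho_1\in(\rho,\rho')$. Let $\Theta$ be a Bernoulli set of density $\rho/\rho_1$, and put $\alpha=(1-\rho/\rho_1)/2$. Call a box $D_w(y)$, with $w_1\le w\le\sqrt n$, *crowded* if at most a fraction $\alpha$ of its sites lie outside $\Theta$. For a box $D$, this is an increasing event of probability at most $q_D=e^{-c|D|}$. Define
$$\mathcal U=\mathsf G_M\cap\bigcup_{D_w(y)\text{ crowded}}D_{10Kw}(y).$$

**Lemma 10.** Given $K\ge1$ and $\varepsilon>0$, if $M$ and then $w_1$ are large enough, $\mathcal U$ is stochastically dominated by a Bernoulli set of density $\varepsilon$.

*Proof.* Inspect the boxes in order of decreasing radius. Select a box if it is crowded and disjoint from those already selected. Given the history and $\Theta$ on the selected boxes, the remaining sites are conditioned on a decreasing event. By Harris, the selected family is dominated by a family in which each $D$ is *on* independently with probability $q_D$.

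For $D=D_w(y)$, put $G_D=\mathsf G_M\cap D_{12Kw}(y)$. The sets $G_D$ of the selected boxes cover $\mathcal U$, and $|G_D|\le CK^dM^{-1/2}|D|$. Let $\mathcal U'$ be the union of the $G_D$ over boxes that are on, together with an independent Bernoulli set $Z$ of density $\varepsilon/2$.

Conditioning on $D$ being on and conditioning on $Z\supset G_D$ give the same law of $\mathcal U'$. Therefore, given $\mathcal U'\setminus\{x\}$, the box $D$ is on with probability at most $q_D(2/\varepsilon)^{|G_D|}$. For large $M$ this is at most $e^{-c|D|/2}$. For large $w_1$, the sum over boxes with $x\in G_D$ is at most $\varepsilon/2$. So every one-site conditional probability of $\mathcal U'$ is at most $\varepsilon$. ∎

**Corollary 11.** Given $K$, for large $M$ and $w_1$, there is a coupling of $\Theta$ with Bernoulli sets $\Lambda\subset\Lambda'$ of densities $\rho,\rho'$ such that:

1. $\Lambda\subset\Theta$ and $\mathcal U\subset\Lambda'$.
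2. If $x$ lies in a component of $\Lambda'$ with at least $k$ sites, and within distance $t$ of $\Lambda^c$, then a path in $\Lambda'$ of length at most $dt+(3k)^{d}$ joins $x$ to $\Lambda'\setminus\Lambda$. Here $k=k(\rho,\rho',d)$.

*Proof.* Take a Bernoulli set $\Upsilon\supset\mathcal U$ of small density, and an independent Bernoulli set $\Lambda_1$ of density $\rho_1$. Put $\Lambda=\Lambda_1\cap\Theta$. Starting from $\Lambda_1\cup\Upsilon$, raise the density to $\rho'$ in $3^{d-1}$ stages. At each stage apply Lemma 9 in all boxes of a tiling of side $3k$, using each shift in $\{0,k,2k\}^{d-1}$ once.

For property 2, follow a shortest lattice path from $x$ to $\Lambda^c$. Either it meets $\Lambda'\setminus\Lambda$, or it reaches a site $x'\in\Lambda$ with a neighbour outside $\Lambda'$. In the second case, some box $D$ of one of the tilings contains $D_k(x')$. The component of $x'$ in $\Lambda'\cap D$ has at least $k$ sites, and $D\not\subset\Lambda'$. If this component were contained in $\Lambda$, the stage using $D$ would have enlarged it, which is impossible. ∎

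## 7. Pivotal edges cannot concentrate in occupied regions

Fix $p_c<p_1<p_2<p_3<p<p_4<1$ and deterministic sets $\Lambda\subset\Lambda'$. Edges over $\Lambda$ are *old* and have a common probability $q\in[p_3,p_4]$. The other edges over $\Lambda'$ are *new* and have probabilities in $[p_1,p_2]$. All remaining edges are absent.

A *tile* is a cube in $[0,M)^d+M\mathbb Z^d$. A vertex is *attached* if its projection is joined to $\mathsf G_M$ in $\Lambda'$.

For a partition into blocks of side $t$, let $V^{(j)}$ be the union of the blocks within block distance $j$ of $V$. Call $V$ *regular* if, in the configuration restricted to $V^{(4)}$, exactly one cluster of diameter at least $t$ meets $V^{(2)}$, and it meets every block of $V^{(2)}$. Adjacency of blocks includes diagonal adjacency.

**Lemma 12.** Let $M$ be large, and consider a region over which $\Lambda'$ contains the grid. There is $c=c(M)>0$ such that:

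1. Any two attached vertices in a cube of tiles are joined inside it with probability at least $c$.
2. A block of side $t$, where $t$ is a large multiple of $M$, is regular with probability at least $1-e^{-ct}$.

*Proof.* A *plate* is a $(d-1)$-dimensional cubic array of tiles, one tile thick. Consider $p_1$-percolation on the grid part of a plate. Call a tile *sound* if the event in (P) holds in every cube of side $\sqrt M$ that meets the tile and lies in this grid part.

The cubes belonging to two tiles with a common face are linked by unit shifts. So if both tiles are sound, the crossing clusters of these cubes are all connected. Soundness has bounded range of dependence and probability tending to one as $M\to\infty$. Since $d-1\ge2$, a Peierls argument joins any two tiles of the plate by sound tiles with probability at least $1/2$.

An attached vertex can reach the grid inside its own tile. By Harris and monotonicity, any two attached vertices of a plate are therefore joined in it with probability at least $c$. The same holds in a cube of tiles and in its outer shell of tiles, using boundedly many overlapping plates. This proves part 1.

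For part 2, use cubes of tiles $Q$ of side about $t/100$, with concentric enlargements $3Q$ and $5Q$. Except with probability $e^{-ct}$, the following hold for all such cubes meeting $V^{(2)}$.

- Clusters of unattached vertices have diameter less than $t/200$, since they lie in tubes of width $M$.
- At most one cluster of $5Q$ joins $3Q$ to $\partial(5Q)$. Indeed, reveal successive shells; in each, two given attached clusters merge with conditional probability at least $c$.
- $Q$ meets a path in $V^{(4)}$ of diameter at least $t$. Indeed, it meets $ct$ disjoint plates, each providing such a path with probability at least $c$.

Chaining adjacent cubes shows that $V$ is regular. ∎

Call a block $V$ of side $t$ *clean* if exactly one cluster of diameter at least $t$ meets $V^{(1)}$, and this cluster meets $V$. Regular blocks are clean.

**Lemma 13.** Take a set of clean blocks inside a cube at distance more than $t$ from $o$ and $z$. Among all other blocks, let $\Gamma$ be the component containing the exterior of the cube. If $o\not\leftrightarrow z$, this remains true after opening every lattice edge with no endpoint in $\Gamma$.

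*Proof.* Adjacent clean blocks have the same distinguished cluster. In each component of $\Gamma^c$, the blocks adjacent to $\Gamma$ are clean, and they form a connected set by boundary connectivity [Ti]. So they share one distinguished cluster.

Consider a path from $o$ to $z$ in the modified configuration. Its initial piece, its final piece, and its passages between different components of $\Gamma^c$ were already open, and have diameter at least $t$. So $o$, $z$ and all the distinguished clusters encountered belong to one original cluster. ∎

**Lemma 14.** Given $\gamma>0$, there is $K$ such that for every large $M$ there are $R,L_0,C$ with the following property. Let $Q$ be a cube of side $L\ge L_0$, made of blocks of side $R$, with $o,z\notin Q$. Assume that:

- the projections of $o$ and $z$ are more than $M$ apart;
- $\Lambda'$ contains the grid over $Q$;
- for some $w\le L/K$, every box $D_w(x)$ centred under $Q$ has at least a fraction $\alpha$ of its sites outside $\Lambda$.

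Let $Q''$ be the concentric cube of side $L/4$, and let $\mathcal E$ be the set of edges within distance $10R$ of a column outside $\Lambda$. Then
$$I(Q'')\le\gamma I(Q)+C\,I(Q\cap\mathcal E).$$

The idea is that pivotal edges lie on a closed wall. A wall that avoids the weaker columns is unlikely, because one of its translates is exponentially more likely.

*Proof.* We use *small* blocks of side $r$ and *big* blocks of side $R$, where $R$ is a multiple of $r$ and $M$. The constants are chosen in the order $r,\beta,\gamma',J,K,M,R,L_0$. Constants written $C$ in this proof depend only on $d$ and $p_1,\dots,p_4$. Where all edges are old, Lemma 12 with a fixed grid shows that a small block is irregular with probability at most $\pi$, and $\pi$ can be made arbitrarily small by the choice of $r$.

Condition on the edges outside $Q$, and put $\mathcal D=\{o\not\leftrightarrow z\}$. We may assume that some edge of $Q$ can be pivotal. Then $o$ and $z$ are joined from outside to attached vertices of $Q$. Lemma 12 and (LS) give
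$$\mathbb P(\mathcal D)\le C_M\,I(Q).\tag{5}$$

*Step 1: the wall.* Let $Q^-$ be the union of the big blocks $V$ with $V^{(10)}\subset Q$. Call a big block $V$, and the small blocks in it, *pure* if $V^{(2)}$ lies over $\Lambda$.

For pure $V$, let $Y_V$ count the small blocks of $V$ that belong to a connected set of at least $R/r$ irregular small blocks in $V^{(1)}$. For impure $V$, put $Y_V=0$. Call $V$ *bad* if it is irregular or $Y_V>0$, and put $X_V=\mathbf 1_{V\text{ bad}}+Y_V$.

For large $R$, there are at most $C^j$ sets of $j$ small blocks in $V^{(1)}$ whose components all have at least $R/r$ blocks. For pure $V$, each such set is entirely irregular with probability at most $\pi^{j/9^d}$. Together with Lemma 12, this gives
$$\mathbb Ee^{X_V}\le1+\pi_R,\qquad\pi_R=e^{-c(M,r)R}.$$

Let $\Gamma_1$ consist of the big blocks outside $Q^-$ and the bad blocks connected to them through bad blocks. Open all lattice edges with no endpoint in $\Gamma_1$, obtaining $\omega_1$.

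Call a small block $v\subset Q^-$ *fine* if it is regular in the original configuration or $v^{(1)}$ avoids $\Gamma_1$. Fine blocks are clean in $\omega_1$. This is immediate in the second case. In the first case, an original cluster of diameter less than $r$ meeting $v^{(1)}$ can grow only by touching a fully opened block of $v^{(2)}$. That block also meets the large cluster.

Let $\Gamma_2$ be the exterior component of the non-fine small blocks. In $\omega_1$, open all lattice edges with no endpoint in $\Gamma_2$, and let $S$ be the resulting cluster of $o$. On $\mathcal D$, two applications of Lemma 13 give $z\notin S$. The edge boundary $\partial S$ is closed in the original configuration and contains every closed pivotal edge. Each of its edges touches $\Gamma_2$.

Let $Q'$ be the concentric cube of side $L/2$. Let $m(F)$ count the blocks of $\Gamma_2$ in a region $F$, and let $b$ count the impure ones in $Q'$. Each block of $\Gamma_2$ in $Q'$ lies in a big block $V$ that belongs or is adjacent to $\Gamma_1$. It also starts a path of irregular small blocks reaching the boundary of $V^{(1)}$. So if it is pure, it is counted by $Y_V$, and $V\in\Gamma_1$.

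*Step 2: the wall is controlled by pivotal edges.* Put $g(V)=\mathbb E[X_V;\,V\in\Gamma_1,\,\mathcal D]$. Condition on the edges outside $V^{(4)}$, and let $t$ be the conditional probability of $\mathcal D$. By Jensen's inequality, the conditional mean of $X_V\mathbf 1_{\mathcal D}$ is at most $t\log(1/t)+t\pi_R$.

Suppose $V\in\Gamma_1$ and $V^{(9)}\subset Q^-$. Then some block at distance $9$ from $V$ is joined to the exterior by bad blocks at distance at least $9$ from $V$. That event does not depend on the edges of $V^{(4)}$. So (LS) gives
$$g(V)\le CI(V^{(4)})+\pi_R\sum_{\operatorname{dist}(V,V')=9}g(V').$$
For $V$ within distance $2R$ of $Q'$, iterate this $\lfloor L/(50R)\rfloor$ times. Bound the remaining terms by $g\le CI(Q)+\mathbb P(\mathcal D)$ and use (5). For any set $\mathcal V$ of such blocks, and large $L$, we obtain
$$\sum_{V\in\mathcal V}g(V)\le C\sum_{V\in\mathcal V}I(V^{(4)})+C\pi_RI(Q).$$
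By the last paragraph of Step 1,
$$\mathbb E[m(Q')-b;\mathcal D]\le CI(Q),\qquad\mathbb E[b;\mathcal D]\le CR^d\big(I(Q\cap\mathcal E)+\pi_RI(Q)\big).\tag{6}$$

*Step 3: translating the wall.* Given small $\beta,\gamma'>0$, choose $J$ with $(1+\beta)^J\ge1/\gamma'$, and put $K=100J$. Choose concentric cubes of small blocks
$$Q''\subset Q_0\subset Q_1\subset\dots\subset Q_{5J}\subset Q'$$
whose radii increase by at least $L/(50J)\ge w+10r$. We claim that, for a suitable $c'=c'(J,r)>0$,
$$\mathbb P\big(\mathcal D,\ m(Q_0)>\gamma'm(Q')+b/\beta\big)\le e^{-c'L}\,\mathbb P(\mathcal D).\tag{7}$$

On this event there is $j$ with $m(Q_{5j+5})\le(1+\beta)m(Q_{5j})$. Write $P_i=Q_{5j+i}$. Let $\Gamma$ be the union of the components of $\Gamma_2\cap P_5$ that meet $P_4$, and let $m$ be its number of blocks. Each component has at least $cL/(Jr)$ blocks. At most $2\beta m$ blocks of $\Gamma$ are impure or outside $P_0$.

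Record the data $(j,\Gamma,S_0)$, where $S_0=S\cap(P_4\setminus\Gamma)$. Membership in $S_0$ is constant along edges of $P_4\setminus\Gamma$. For large $L$ there are at most $JC^m$ possible data with a given $m$.

Fix the data. Let $W$ be the set of edges touching a pure block of $\Gamma\cap P_0$; all these edges are old. Call a vertex set *compatible* if it agrees with $S_0$ on $P_4\setminus\Gamma$. Define two decreasing events:

- $E$: some compatible $S'$ has all edges of $\partial S'\cap W$ closed;
- $O$: some compatible $S''$ contains $o$ but not $z$, and all edges of $\partial S''$ with both ends outside $P_1$ are closed.

The set $S$ witnesses both events. Moreover, $\Gamma\cap P_0$ contains at least $m/2$ pure irregular blocks. Their irregularity and the event $E$ depend only on edges inside $P_1$. Hence
$$\mathbb P(\mathcal D,\text{data})\le\mathbb P(O)\min\{\mathbb P(E),\pi^{cm}\}.\tag{8}$$

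For a horizontal vector $s$ with $|s|\le w$, let $E+s$ be the translate of $E$. We next show that
$$\mathbb P(\mathcal D)\ge e^{-Cr^d\beta m}\,\mathbb P(O)\,\mathbb P(E+s).\tag{9}$$
Let $P$ be a concentric cube between $P_2$ and $P_3$. On $O\cap(E+s)$, consider the set $((S'+s)\cap P)\cup(S''\setminus P)$, which contains $o$ but not $z$. Its boundary edges are of three kinds.

- Those outside $P$ are closed.
- Those inside $P$ are closed, except possibly translates of edges that touch $\Gamma$ and are not in $W$. There are at most $Cr^d\beta m$ such edges.
- An edge $uv$ with $u\in P$ and $v\notin P$ can occur only if $v$, or a shortest path of fixed shape from $u$ to $u-s$, meets $\Gamma\setminus P_0$. Averaging over at least $w+1$ choices of $P$, we can choose $P$ with at most $Cr^d\beta m$ such edges.

The exceptional edges depend only on the data and on $s$. Closing them forces $\mathcal D$, so Harris gives (9).

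Now choose $s$ uniformly at random. The translated configuration on $W$ is distributed as $q$-percolation with an independent random set $F$ of edges erased. By the density assumption, each edge lies in $F$ with probability at least $\alpha'=\alpha(1-p_2/p_3)$.

Let $\mu=\mathbb P_q(\,\cdot\mid E)$, and let $E_F$ be the event that $E$ holds after erasing $F$. Since $E$ is decreasing, the marginal of $\mu$ on $W\setminus F$ is supported on $E_F$. So $\log(1/\mathbb P_q(E_F))$ is at most the relative entropy of that marginal. By (Sh) and Jensen's inequality,
$$\operatorname{avg}_s\mathbb P(E+s)\ge\mathbb P(E)^{1-\alpha'}.$$
Combining this with (8) and (9),
$$\mathbb P(\mathcal D,\text{data})\le\pi^{c\alpha'm}e^{Cr^d\beta m}\,\mathbb P(\mathcal D).$$
Choose $r$ large and then $\beta$ small, so that summing over the data with a given $m$ yields at most $Je^{-m}\mathbb P(\mathcal D)$. Summing over $m\ge cL/(Jr)$ proves (7).

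*Step 4: conclusion.* Closed pivotal edges touch $\Gamma_2$, so (7) gives
$$I(Q'')\le Cr^d\Big(\gamma'\,\mathbb E[m(Q');\mathcal D]+\beta^{-1}\mathbb E[b;\mathcal D]+L^de^{-c'L}\,\mathbb P(\mathcal D)\Big).$$
Insert (5) and (6). First choose $\gamma'$ small in terms of $r$ and $\gamma$; this fixes $K$ independently of $M$. Given $M$, choose $R$ so that $r^d\beta^{-1}R^d\pi_R$ is small, and then choose $L_0$ large. Averaging over the edges outside $Q$ finishes the proof. ∎

## 8. Proof of Theorem A

*Proof of Proposition 8.* Let $N_0=N_0(d)$ be the overlap constant obtained below, and take $K$ from Lemma 14 with $\gamma=1/(2N_0)$. Choose $M$, then $R$, then $w_1$ large, and couple the environments by Corollary 11. Let $o=0$ and $z=je_1$ with $j>M+k$. We discard the event that some crowded box has radius at least $\sqrt n/2$; its probability tends to zero as $n\to\infty$.

For a vertex $x$ with projection $\bar x$, define
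$$\ell(x)=\max\Big(0,\ \max_{D_w(y)\text{ crowded}}\Big(w-\frac{|\bar x-y|}{10K}\Big)\Big).$$
This function is $1/(10K)$-Lipschitz. The laws of $\ell(o)$ and $\ell(z)$ are tight, uniformly in $n$ and $j$.

Call $x$ *deep* if $D_{w_1}(\bar x)\subset\Lambda$. That box is then crowded, so $\ell(x)\ge w_1$. For deep $x$, let $Q_x$ be a cube of big blocks with centre $x$ and radius $K\ell(x)$, up to errors $O(R)$. The grid is present over $Q_x$, because $\mathcal U\subset\Lambda'$. By the Lipschitz property, no box of radius $\lceil3\ell(x)/2\rceil$ centred under $Q_x$ is crowded. So Lemma 14 applies to $Q_x$ unless it contains $o$ or $z$.

Choose a maximal family of deep vertices for which the boxes $B_{K\ell(x)/20}(x)$ are disjoint. By the Lipschitz property, the corresponding cubes $Q_x''$ cover all edges with a deep endpoint. A volume count shows that the cubes $Q_x$ overlap at most $N_0(d)$ times.

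Call an edge *shallow* if it has no deep endpoint; all edges of $\mathcal E$ are shallow. Sum Lemma 14 over the family, using $I_e\le Cf$ in the cubes that contain $o$ or $z$. With $\mathcal N=1+\ell(o)^d+\ell(z)^d$, this gives
$$I(\text{all})\le\tfrac12I(\text{all})+CI(\text{shallow})+C\mathcal Nf .$$

An edge with $I_e>0$ lies over a component of $\Lambda'$ containing the projections of both $o$ and $z$. If the edge is shallow, Corollary 11 provides a bounded chain of plaquettes from it to a new edge. By (4), $I(\text{shallow})\le CI(\text{new})+Cf$. Hence
$$I(\text{old})\le CI(\text{new})+C\mathcal Nf,$$
where $C$ does not depend on $n$, $j$ or the environments.

Interpolate linearly, lowering the old probability from $p+\delta$ to $p-\delta$ and raising the new one from $p_1$ to $p_2$. For a small fixed $\delta$, Russo's formula gives $f'\ge-\mathcal Nf$. Therefore, on the torus,
$$\mathbb P^{\Lambda'}_{p-\delta}(o\leftrightarrow z)\ge e^{-\mathcal N}\,\mathbb P^\Lambda_{p+\delta}(o\leftrightarrow z).\tag{10}$$

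Suppose that at $(\rho,p+\delta)$ the origin percolates with probability $\theta>0$. Every infinite cluster lies over the unique infinite component of $\Lambda$, where the edges have finite energy given $\Lambda$. So the Burton–Keane argument [G, §8.2] shows that the infinite cluster is unique. By Harris, any two vertices are connected with averaged probability at least $\theta^2$.

Average (10) and let $n\to\infty$. By tightness of $\mathcal N$, the probability at $(\rho',p-\delta)$ that $0\leftrightarrow\partial B_j$ is bounded below uniformly in $j$. So that model percolates. ∎

*Proof of Theorem A.* Let $\rho_c<\rho<\rho'<1$ and $p=p_c(\rho)$. By Proposition 7, $p_c<p\le1/2$. Proposition 8 then gives $p_c(\rho')\le p-\delta<p_c(\rho)$. The case $\rho'=1$ is Proposition 7. ∎

## References

- [AG] M. Aizenman, G. Grimmett, *Strict monotonicity for critical points in percolation and ferromagnetic models*, J. Stat. Phys. 63 (1991).
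- [BR] A. Blanc-Renaudie, *Notes on Kozma and Nitzan's proof of θ(p_c)=0*, arXiv:2610.10502.
- [BSSS] E. Borel, M. Sá, R. Sanchis, R. Silva, *Near-critical percolation with sparse reinforcements*, arXiv:2608.17073.
- [CK] M. Campanino, A. Klein, *Decay of two-point functions for (d+1)-dimensional percolation, Ising and Potts models with d-dimensional disorder*, Comm. Math. Phys. 135 (1991).
- [CS] L. Chayes, R. Schonmann, *Mixed percolation as a bridge between site and bond percolation*, Ann. Appl. Probab. 10 (2000).
- [CSS] M. Castro, R. Sanchis, R. Silva, *Critical percolation on slabs with random columnar disorder*, arXiv:2408.10927.
- [DHKS] H. Duminil-Copin, M. Hilário, G. Kozma, V. Sidoravicius, *Brochette percolation*, Israel J. Math. 225 (2018).
- [DKT] H. Duminil-Copin, G. Kozma, V. Tassion, *Upper bounds on the percolation correlation length*, arXiv:1902.03207.
- [G] G. Grimmett, *Percolation*, 2nd ed., Springer, 1999.
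- [GHS] P. Grassberger, M. Hilário, V. Sidoravicius, *Percolation in media with columnar disorder*, J. Stat. Phys. 168 (2017).
- [GM] G. Grimmett, J. Marstrand, *The supercritical phase of percolation is well behaved*, Proc. R. Soc. Lond. A 430 (1990).
- [Go] J.-B. Gouéré, *On the proof of the Kozma–Nitzan conjecture*, arXiv:2610.30063.
- [H] T. Hutchcroft, *Power-law bounds for critical long-range percolation below the upper-critical dimension*, arXiv:2008.11197.
- [HSS] M. Hilário, M. Sá, R. Sanchis, *Strict inequality for bond percolation on a dilute lattice with columnar disorder*, arXiv:2004.14739.
- [KN] G. Kozma, S. Nitzan, *A reduction of the θ(p_c)=0 problem to a conjectured inequality*, arXiv:2401.12397.
- [P] A. Pisztora, *Surface order large deviations for Ising, Potts and percolation models*, Probab. Theory Relat. Fields 104 (1996).
- [Ti] Á. Timár, *Boundary-connectivity via graph theory*, Proc. Amer. Math. Soc. 141 (2013).
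- [TV] T. Tao, V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.
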